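\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{a4wide}

\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Sph{\mathbb S^{N-1}}
\def\M{\mathcal M}
\def\La{\mathcal L}
\def\K{\mathcal K}
\def\X{\mathcal X}
\DeclareMathOperator{\dv}{div}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assumption}[theo]{Assumption}

\title{Facets and pinning for the Allen--Cahn equation in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study a balanced bistable equation with periodic coefficients in dimension $N\ge2$. We prove that its effective surface tension is strictly convex, and we determine the dimension and orientation of every face of the Wulff shape from the gaps between plane-like minimizers. This settles questions left open by Morfe and by Feldman and Morfe. We then show that, in any direction, fronts are pinned under a weak bias exactly when there are gaps. Consequently, large droplets invade under every positive bias if and only if the Wulff shape has no facet. For the quartic potential with a generic smooth weight, there is a facet in every rational direction. The main tools are a dual formula for the surface tension, in terms of a Hamilton--Jacobi inequality, and perturbations of the potential inside the gaps.
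\end{abstract}

\section{Introduction}\label{s:intro}

This paper is concerned with the equation
\[
(P^h)\qquad \partial_t u=\dv(a(x)\nabla u)-W_u(x,u)+h(x,u)\quad\text{in }(0,\infty)\times\R^N,\qquad N\ge2 .
\]
Here $u\in[0,1]$ is a phase field or a population density, $W$ is a potential with two wells of equal depth, and $h$ is a bias which may favor one of the wells. All coefficients are \emph{periodic}, that is, invariant under the translations of $x$ by $\Z^N$.

When $h=0$, the equation is the gradient flow of
\[
E(v;\Omega)=\int_\Omega e(v)\,dx,\qquad e(v)=\tfrac12\,a(x)\nabla v\cdot\nabla v+W(x,v).
\]
On large scales, an interface with normal $n$ costs an energy $\sigma(n)$ per unit area, called the \emph{surface tension}. The associated equilibrium crystal is the \emph{Wulff shape}
\[
\K=\{c\in\R^N:\ c\cdot n\le\sigma(n)\text{ for all }n\in\Sph\}.
\]
In a homogeneous medium $\K$ is an ellipsoid, and any positive bias sets the interfaces in motion. In a periodic medium interfaces may be pinned. We want to describe the boundary of $\K$ and to relate it to pinning.

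\medskip
The following hypotheses are in force throughout the paper.

\begin{assumption}[Balanced periodic medium]\label{hyp:medium}
The functions $a$ and $W$ are measurable and periodic in $x$. For some $\Lambda\ge1$:
\begin{enumerate}[$(i)$]
\item the matrix $a(x)$ is symmetric and $\Lambda^{-1}I\le a(x)\le\Lambda I$;
\item $W(x,\cdot)\in C^1([0,1])$ and $W_u(x,\cdot)$ is $\Lambda$-Lipschitz;
\item $W$ and $W_u$ vanish at $u=0$ and $u=1$, and $\inf_xW(x,u)>0$ for each $u\in(0,1)$.
\end{enumerate}
\end{assumption}

A \emph{bias} is a function $h$, measurable and periodic in $x$, such that $h(x,0)=h(x,1)=0$ and $\|h\|:=\sup_x\mathrm{Lip}\,h(x,\cdot)<\infty$. It is \emph{positive} if $h>0$ for $0<u<1$. We extend $W$ and $h$ by $0$ for $u\notin[0,1]$. The results on the dynamics, and only these, use one more hypothesis.

\begin{assumption}[Nondegenerate wells]\label{hyp:wells}
There is $\rho\in(0,\frac12)$ such that, for all $x$, the map $u\mapsto W_u(x,u)-\rho u$ is nondecreasing on $[0,\rho]$ and on $[1-\rho,1]$.
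\end{assumption}

The standard example is
\begin{equation}\label{quartic}
a=I,\qquad W(x,u)=\theta(x)u^2(1-u)^2,
\end{equation}
with a positive, continuous and periodic weight $\theta$. We never assume that the transition layer is thin, or thick, compared with the period.

\medskip
We turn to earlier work. The surface tension was obtained by $\Gamma$-convergence by Ansini, Braides and Chiad\`o Piat \cite{ABC}. See \cite{CFHP,Mar} for potentials depending on $x$, and \cite{CFLV} for bounds on $\sigma$. This approach shows that $\sigma$ is convex. Finer information should come from the \emph{plane-like minimizers} of $E$, which belong to the theory of Moser \cite{Mos} and Bangert \cite{Ban}. They were constructed by Valdinoci \cite{Val}, following Caffarelli and de la Llave \cite{CL}.

In several related problems, the effective energy is known to be strictly convex, and its corners correspond to gaps between minimizers. Results of this kind are due to Mather \cite{Mat} for twist maps, to Senn \cite{Sen1,Sen2} for Moser's minimizers with linear growth, and to Auer and Bangert \cite{AB} and Chambolle, Goldman and Novaga \cite{CGN} for sharp interfaces. See also \cite{CK} for lattice systems. These results do not cover diffuse interfaces, for which Morfe \cite{Mor} raised the questions of strict convexity and differentiability. He proved that $\sigma$ is $C^2$ in laminar media, in the directions that cross the layers. Feldman and Morfe \cite{FM} showed that gaps occur for generic continuous weights and suitable small layer widths. They expected the gaps to determine the subdifferential of $\sigma$, and pointed out that this was unproved. As a result, they obtained generic corners for sharp interfaces only.

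Examples of pinning in periodic media are given in \cite{Xin,DY,DHZ,FM}. For Frenkel--Kontorova chains, Qin and Wang \cite{QW} proved that the depinning force vanishes exactly when there is an invariant circle. We know of no such criterion for $(P^h)$.

We answer the questions of strict convexity and differentiability in every dimension, and we prove a pinning criterion for every direction. As in \cite{CT,CGN}, subgradients of $\sigma$ are represented by calibrations. Since $E$ is not convex, our calibrations live in the space of pairs $(x,u)$, as in \cite{ABD,BF}. The upper bound on the faces adapts the scheme of \cite{CGN}. For the lower bound and for pinning we modify $W$ inside a gap, in the spirit of Massart's use of the complement of the Aubry set \cite{Mas}.

\section{Some known results}\label{s:known}

We collect here the basic facts on minimizers and on the surface tension. We write $Q=[0,1)^N$, $\T^N=\R^N/\Z^N$, $B_R=B_R(0)$ and $\X=\{v\in H^1_{loc}(\R^N):0\le v\le1\}$. The volume of the unit ball of $\R^{N-1}$ is $\omega$. For $n\in\Sph$, a \emph{slab} is a set $\{|x\cdot n|\le L\}$, and
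\[
\Gamma(n)=\{k\in\Z^N:\ k\cdot n=0\}.
\]
The direction $n$ is \emph{rational} if $\Gamma(n)$ has rank $N-1$. The orthogonal complement of $\Gamma(n)$ is spanned by integer vectors. Hence every $n$ is a limit of rational directions $n_j\perp\Gamma(n)$.

\subsection{Steady states and minimizers}

A \emph{steady state} of $(P^h)$ is a time-independent weak solution in $\X$. A \emph{minimizer} is a function $u\in\X$ such that $E(u;B)\le E(u+\psi;B)$ for all balls $B$ and all $\psi\in H^1_0(B)$. By truncation, competitors may be taken in $\X$. Minimizers are steady states of $(P^0)$. The following facts come from the De Giorgi--Nash--Moser theory \cite[Chapter 8]{GT} and Caccioppoli's inequality.

\begin{enumerate}
\item[(E1)] Steady states are bounded in $C^\alpha(B_1(y))$ and in $H^1(B_1(y))$, uniformly in $y$. They form a compact set for locally uniform convergence.
\item[(E2)] If $u\le v$ are steady states of the same equation, then $\sup_{B_r(y)}(v-u)\le C_r\inf_{B_r(y)}(v-u)$. This applies in particular with $u\equiv0$ or $v\equiv1$. Moreover, a continuous nonnegative supersolution of $-\dv(a\nabla w)+qw=0$, with $q$ bounded, is positive or identically zero.
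\item[(E3)] If $u_j$ is a minimizer for a potential $W_j$, and $\partial_uW_j\to W_u$ uniformly, then a subsequence converges locally uniformly and in $H^1_{loc}$ to a minimizer for $W$.
\item[(E4)] Minimizers satisfy $E(u;B_R(y))\le CR^{N-1}$ for $R\ge2$. To see this, compare $u$ with its cut-off vanishing in $B_{R-1}(y)$.
\end{enumerate}

\subsection{Plane-like minimizers}

\begin{defi}[Leaves and gaps]
Let $\M(n)$ be the set of minimizers $u$, other than $0$ and $1$, such that
\begin{equation}\label{birkhoff}
u(\cdot+k)\ge u\quad\text{for all }k\in\Z^N\text{ with }k\cdot n\ge0 .
\end{equation}
Its elements are called leaves, and the union of their graphs is denoted by $\La(n)\subset\R^N\times(0,1)$. We say that $n$ is foliated if $\La(n)=\R^N\times(0,1)$, and that $n$ has gaps otherwise.
\end{defi}

Condition \eqref{birkhoff} is the strong Birkhoff property. It implies that $u$ is $\Gamma(n)$-periodic. The sets $\M(n)$ and $\La(n)$ are invariant under integer translations.

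We call $v\in\X$ \emph{flat in the direction $n$} if $\|\nabla v\|_{L^2(B_1(y))}$ is bounded and if, uniformly,
\[
\|v\|_{H^1(B_1(y))}\to0\ \text{ as }y\cdot n\to-\infty,\qquad
\|1-v\|_{H^1(B_1(y))}\to0\ \text{ as }y\cdot n\to+\infty .
\]
The next proposition is essentially contained in \cite{Val,Mor}. Our hypotheses differ slightly, so we include a proof.

\begin{prop}[Existence and flatness of leaves]\label{prop:exist}
For every $n$, the set $\M(n)$ is nonempty. Each leaf is flat in the direction $n$, and tends uniformly to $0$ as $x\cdot n\to-\infty$ and to $1$ as $x\cdot n\to+\infty$.
\end{prop}

\begin{proof}
Let $u\in\M(n)$ and $\eta>0$. Suppose that $u(x_0)\ge\eta$ and $u(x_1)\le1-\eta$, and set $\ell=(x_1-x_0)\cdot n$. Let $x_0\cdot n+\sqrt N\le x\cdot n\le x_1\cdot n-\sqrt N$. Choose $k\in\Z^N$ with $|x-k-x_0|\le\sqrt N$. Then $k\cdot n\ge0$, so $u(x)\ge u(x-k)\ge\eta/C$ by (E2). Likewise $1-u(x)\ge\eta/C$. Thus $W(x,u)\ge c(\eta)>0$ on a ball of radius $\ell/2-\sqrt N$, and (E4) bounds $\ell$ in terms of $\eta$. Since $0<u(0)<1$, the uniform limits follow. Caccioppoli's inequality then gives flatness.

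To prove existence, assume first that $n$ is rational, and write $\Gamma=\Gamma(n)$. Given a subgroup $\Gamma'\subset\Gamma$ of finite index, minimize $E(\cdot\,;\R^N/\Gamma')$ among the $\Gamma'$-periodic functions of $\X$ which equal $0$ for $x\cdot n\le-M$ and $1$ for $x\cdot n\ge M$. The identity
\begin{equation}\label{modular}
e(u\wedge v)+e(u\vee v)=e(u)+e(v)
\end{equation}
shows that the set of solutions of this problem is stable under $\wedge$. Taking the minimum of the $\Gamma$-translates of a solution, we see that the minimal value is $[\Gamma:\Gamma']\,m_M$, where $m_M$ is the value for $\Gamma$. Note that $m_M$ decreases to a limit as $M\to\infty$.

For $\Gamma'=\Gamma$, let $u_M$ be the solution with least integral over $\{|x\cdot n|\le M\}/\Gamma$. It is the smallest solution. If $k\cdot n\ge0$, then $u_M\wedge u_M(\cdot+k)$ is admissible, and $u_M\vee u_M(\cdot+k)$ is admissible for the translated problem. By \eqref{modular} the first function is a solution. Hence $u_M$ satisfies \eqref{birkhoff}.

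Fix $k_0\in\Z^N$ with $k_0\cdot n>0$. Choose an integer translate $w_M$ of $u_M$ with $\int_Qw_M\le\frac12\le\int_Qw_M(\cdot+k_0)$. A subsequence converges weakly in $H^1_{loc}$ to some $u$, which satisfies \eqref{birkhoff} and is neither $0$ nor $1$. Suppose that some $\psi\in H^1_0(B)$ lowers the energy of $u$ by more than $\gamma>0$. Then it does the same for $w_M$ when $M$ is large. Repeat $\psi$ along a sparse subgroup $\Gamma'$ and truncate. This gives $[\Gamma:\Gamma'](m_M-m_{M'})\ge\gamma$ for large $M'$, which is impossible as $M\to\infty$. So $u\in\M(n)$.

For a general $n$, take rational $n_j\to n$ with $n_j\perp\Gamma(n)$, and $u_j\in\M(n_j)$ taking the value $\frac12$ in $Q$. By (E3) a subsequence converges, and the limit belongs to $\M(n)$.
\end{proof}

\begin{lem}[Persistence of gaps]\label{lem:persist}
Let $K\subset\R^N\times(0,1)$ be compact and disjoint from $\La(n)$. Let $n_j\to n$ with $n_j\perp\Gamma(n)$. Let $W_j$ satisfy Assumption \ref{hyp:medium}, with $\partial_uW_j\to W_u$ uniformly. Then, for large $j$, the leaves of $W_j$ in the direction $n_j$ avoid $K$. Moreover, $\La(n)$ is closed in $\R^N\times(0,1)$.
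\end{lem}

\begin{proof}
By (E3), a sequence of such leaves meeting a fixed compact subset of $\R^N\times(0,1)$ has a subsequence converging to a minimizer other than $0$ and $1$. The limit satisfies \eqref{birkhoff}, because $k\cdot n\ge0$ implies $k\cdot n_j\ge0$ for large $j$. Both assertions follow.
\end{proof}

\subsection{The surface tension}

Set $\bar u_n(x)=\frac12(1+\tanh(x\cdot n))$ and
\begin{equation}\label{cell}
m(n,R)=\min\{E(v;B_R):v\in\bar u_n+H^1_0(B_R)\},\qquad
\sigma(n)=\lim_{R\to\infty}\frac{m(n,R)}{\omega R^{N-1}} .
\end{equation}
We extend $\sigma$ to $\R^N$ by positive $1$-homogeneity. That the limit exists and is convex is known \cite{ABC,CFHP,Mar}, and Proposition \ref{prop:dual} proves it again under our hypotheses. Thus $\sigma$ is the support function of $\K$, and
\[
\partial\sigma(n)=\{c\in\K:\ c\cdot n=\sigma(n)\}
\]
is the face of $\K$ with outer normal $n$. A face of dimension $N-1$ is a \emph{facet}.

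\begin{lem}[Energy of flat functions]\label{lem:glue}
If $v$ is flat in the direction $n$ and $u\in\M(n)$, then
\[
m(n,R)\le E(v;B_R)+o(R^{N-1}),\qquad E(u;B_R)\le m(n,R-1)+o(R^{N-1}).
\]
The first estimate is uniform over families that are uniformly flat.
\end{lem}

\begin{proof}
Interpolate between two flat functions across $B_R\setminus B_{R-1}$, using a $1$-Lipschitz cut-off. This shell is covered by $O(R^{N-1})$ unit balls, of which $O(R^{N-2})$ meet a given slab. Hence the interpolation has energy $o(R^{N-1})$ in the shell. For the first estimate, join $v$ inside to $\bar u_n$ outside. For the second, join the solution of the problem $m(n,R-1)$ to $u$, and use the minimality of $u$.
\end{proof}

Once the limit in \eqref{cell} is known to exist, the lemma gives
\begin{equation}\label{perarea}
\sigma(n)=\lim_{R\to\infty}\frac{E(u;B_R)}{\omega R^{N-1}}\le\liminf_{R\to\infty}\frac{E(v;B_R)}{\omega R^{N-1}}
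\qquad\text{for }u\in\M(n)\text{ and }v\text{ flat}.
\end{equation}

\section{Main results}\label{s:main}

The first two theorems describe the boundary of the Wulff shape. They require only Assumption \ref{hyp:medium}.

\begin{theo}[Strict convexity]\label{th:strict}
If $p,q\in\R^N\setminus\{0\}$ are not positively proportional, then $\sigma(p+q)<\sigma(p)+\sigma(q)$. Equivalently, $\K$ is a convex body with $C^1$ boundary.
\end{theo}

\begin{theo}[Faces of the Wulff shape]\label{th:faces}
Let $n\in\Sph$.
\begin{enumerate}[$(i)$]
\item If $n$ is foliated, then $\sigma$ is differentiable at $n$.
\item If $n$ has gaps, then the affine hull of $\partial\sigma(n)$ is a translate of $\mathrm{span}\,\Gamma(n)$.
\end{enumerate}
\end{theo}

In particular, $\sigma$ is differentiable at $n$ whenever $\Gamma(n)=\{0\}$. The normals to the facets of $\K$ are exactly the rational directions with gaps.

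The next two theorems concern the dynamics. A \emph{standing front} in the direction $n$ is a steady state which tends uniformly to $0$ as $x\cdot n\to-\infty$ and to $1$ as $x\cdot n\to+\infty$.

\begin{theo}[Pinning criterion]\label{th:pinning}
Let Assumption \ref{hyp:wells} hold. For any $n\in\Sph$, the following are equivalent.
\begin{enumerate}[$(i)$]
\item The direction $n$ has gaps.
\item There is $\delta>0$ such that $(P^h)$ has a standing front in the direction $n$ whenever $\|h\|\le\delta$.
\item For some positive bias $h$, the equation $(P^h)$ has a standing front in the direction $n$.
\end{enumerate}
\end{theo}

We say that $(P^h)$ \emph{allows invasion} if some solution, whose initial datum $u_0\ge0$ has compact support and satisfies $\sup u_0<1$, converges to $1$ locally uniformly as $t\to\infty$.

\begin{theo}[Invasion or blocking]\label{th:alternative}
Let Assumption \ref{hyp:wells} hold.
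\begin{enumerate}[$(i)$]
\item If $\K$ has no facet, then every direction is foliated, $\sigma\in C^1(\R^N\setminus\{0\})$, and $(P^h)$ allows invasion for every positive bias $h$.
\item If $\K$ has a facet, then $(P^h)$ does not allow invasion when $\|h\|$ is small enough.
\item Suppose that no closed hemisphere contains all the normals to the facets. If $\|h\|$ is small enough, then every solution with a datum $u_0$ as above tends to $0$ as $|x|\to\infty$, uniformly in $t\ge0$.
\end{enumerate}
\end{theo}

Homogeneous media fall in case $(i)$. The last theorem shows that case $(iii)$ is the typical one. No smallness of the layer width is needed, and the weights may be as smooth as we like.

\begin{theo}[Generic media]\label{th:generic}
Consider the medium \eqref{quartic}, and let $r\in\{0,1,\dots,\infty\}$. For each rational $n$, the weights for which $\K$ has a facet with normal $n$ form an open and dense subset of $\{\theta\in C^r(\T^N):\theta>0\}$. Hence, for a residual set of weights, $\K$ has a facet in every rational direction.
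\end{theo}

The proofs proceed as follows. Section \ref{s:dual} identifies $\K$ with the set of fluxes of calibrations. In Section \ref{s:strict} we show that a calibration with flux in $\partial\sigma(n)$ calibrates every leaf of $\M(n)$, which yields Theorem \ref{th:strict}. Section \ref{s:faces} bounds the faces from above and from below. Theorems \ref{th:pinning} and \ref{th:alternative} are proved in Section \ref{s:dynamics}, and Theorem \ref{th:generic} in Section \ref{s:generic}.

\section{A dual formula for the surface tension}\label{s:dual}

\subsection{Calibrations}

Given $z\in L^2(\T^N\times(0,1);\R^N)$, extended by $0$ for $s\notin(0,1)$, we set
\[
Z(x,s)=\int_0^sz(x,t)\,dt,\qquad c(z)=\int_QZ(x,1)\,dx .
\]

\begin{defi}[Calibration]
The field $z$ is a calibration, with flux $c(z)$, if for almost every $s\in(0,1)$
\begin{equation}\label{HJ}
\dv_xZ(\cdot,s)+\tfrac12\,(a^{-1}z\cdot z)(\cdot,s)\le W(\cdot,s)\quad\text{in }\mathcal D'(\R^N).
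\end{equation}
\end{defi}

Letting $s\uparrow1$ gives $\dv Z(\cdot,1)\le0$, so \eqref{HJ} holds for almost every $s\in\R$. Integrating \eqref{HJ} over $\T^N$ bounds $z$ in $L^2$. The set of calibrations is thus bounded, closed and convex, and it contains $0$. Therefore the set $\K'$ of their fluxes is nonempty, convex and compact.

For a calibration $z$ and $v\in\X$, we define
\[
F_v(x)=Z(x,v(x)),\qquad D_v=e(v)-\dv F_v .
\]
We say that $z$ \emph{calibrates} $v$ if $D_v=0$. Let $(\beta_\ep)$ be a standard mollifier on $\R$.

\begin{lem}[The defect measure]\label{lem:defect}
Let $z$ be a calibration and $v\in\X$.
\begin{enumerate}[$(i)$]
\item $D_v$ is a nonnegative measure. More precisely, for Lipschitz $\varphi\ge0$ with compact support,
\[
\limsup_{\ep\to0}\iint\varphi(x)\,\beta_\ep(s-v(x))\,|z(x,s)-a\nabla v(x)|^2\,ds\,dx\le2\Lambda\langle D_v,\varphi\rangle .
\]
\item If $z$ calibrates $v$, then $v$ is a minimizer. If $z$ calibrates $u$ and $v$, then $u<v$, $u\equiv v$ or $u>v$.
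\item If $v$ is flat in the direction $n$ and $\varphi\in C_c^\infty(\R^N)$, then
\[
\lim_{R\to\infty}R^{1-N}\langle\dv F_v,\varphi(\cdot/R)\rangle=(c(z)\cdot n)\int_{n^\perp}\varphi .
\]
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Write $\beta=\beta_\ep(s-v(x))$. The function $\varphi\beta$ is nonnegative, compactly supported in $x$, and lies in $H^1\cap L^\infty$. By approximation it is an admissible test function in \eqref{HJ}. We integrate the resulting inequality in $s$. Since $\int Z\,\partial_s\beta\,ds=-\int z\beta\,ds$, we get
\[
\iint\varphi\beta\,\big(\tfrac12a^{-1}z\cdot z-z\cdot\nabla v\big)\le\iint\beta\,\big(\nabla\varphi\cdot Z+\varphi W(x,s)\big).
\]
Add $\frac12\int\varphi\,a\nabla v\cdot\nabla v$ to both sides. The left integrand becomes $\frac12\varphi\beta\,a^{-1}(z-a\nabla v)\cdot(z-a\nabla v)$, and the right side tends to $\langle D_v,\varphi\rangle$ as $\ep\to0$.

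$(ii)$ Let $w\in\X$ coincide with $v$ outside a ball $B$, and let $\varphi=1$ near $\overline B$. Then
\[
E(w;B)-E(v;B)=\langle D_w-D_v,\varphi\rangle,
\]
which is nonnegative if $D_v=0$. Next, \eqref{modular} gives $D_{u\wedge v}+D_{u\vee v}=D_u+D_v$. If $u$ and $v$ are calibrated, so is $u\wedge v$, which is then a minimizer. We conclude by applying (E2) to $u\wedge v\le u$ and to $u\wedge v\le v$.

$(iii)$ Let $\chi$ be the indicator function of $\{x\cdot n>0\}$. Then
\[
|F_v(x)-\chi(x)Z(x,1)|\le|v(x)-\chi(x)|^{1/2}\,\|z(x,\cdot)\|_{L^2(0,1)}.
\]
By flatness and periodicity, $F_v(R\,\cdot)$ converges to $\chi\,c(z)$ in the sense of distributions. It remains to take the divergence.
\end{proof}

\subsection{The Wulff shape as a set of fluxes}

\begin{prop}[Duality]\label{prop:dual}
The limit in \eqref{cell} exists and $\sigma(n)=\max_{c\in\K'}c\cdot n$. In particular $\K=\K'$.
\end{prop}

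\begin{proof}
Let $\sigma_-\le\sigma_+$ be the lower and upper limits in \eqref{cell}.

Let $z$ be a calibration. Let $v\in\X$ realize $m(n,R)$ and equal $\bar u_n$ outside $B_R$. Take $\varphi\in C^\infty_c(B_{1+\delta})$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_1$. Since $D_v\ge0$,
\[
m(n,R)+E(\bar u_n;B_{(1+\delta)R}\setminus B_R)\ge\langle\dv F_v,\varphi(\cdot/R)\rangle=\langle\dv F_{\bar u_n},\varphi(\cdot/R)\rangle .
\]
Divide by $\omega R^{N-1}$, then let $R\to\infty$ and $\delta\to0$. Lemma \ref{lem:defect} $(iii)$ gives $\sigma_-\ge c(z)\cdot n$. It remains to find a calibration with $c(z)\cdot n\ge\sigma_+$.

For a smooth positive function $\mu$ on $\T^N\times[0,1]$, set
\[
S(x,s)=x\cdot n+\int_s^1\mu(x,t)\,dt,\qquad
g(x)=\int_0^1\Big(\frac{a\nabla_xS\cdot\nabla_xS}{2\mu}+\mu W\Big)ds,\qquad J(\mu)=\int_Qg .
\]
We claim that $J(\mu)\ge\sigma_+$. Define $v_\tau(x)$ by $S(x,v_\tau(x))=\tau$, with $v_\tau=0$ where $S(x,0)\le\tau$ and $v_\tau=1$ where $x\cdot n\ge\tau$. Where $0<v_\tau<1$ we have $\nabla v_\tau=\nabla_xS/\mu$. The change of variables $s=v_\tau(x)$ therefore gives $\int_\R e(v_\tau)(x)\,d\tau=g(x)$. As $g$ is periodic,
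\[
\int_0^TE(v_\tau;B_R)\,d\tau\le\int_{B_R\cap\{-\max\mu\le x\cdot n\le T\}}g\le J(\mu)\,(T+\max\mu+2\sqrt N)\,\omega(R+\sqrt N)^{N-1}.
\]
The functions $v_\tau$, $0\le\tau\le T$, are uniformly flat. The claim follows from Lemma \ref{lem:glue}, on letting $R\to\infty$ and then $T\to\infty$.

Now define, for $z\in L^2$ and with integrals over $Q\times(0,1)$,
\begin{align*}
L(z,\mu)&=\iint\big(z\cdot\nabla_xS-\tfrac12\mu\,a^{-1}z\cdot z+\mu W\big)\\
&=c(z)\cdot n+\iint\big(Z\cdot\nabla_x\mu-\tfrac12\mu\,a^{-1}z\cdot z+\mu W\big).
\end{align*}
This function is affine in $\mu$, and concave and weakly upper semicontinuous in $z$. Its maximum in $z$ is $J(\mu)$, attained at $z=a\nabla_xS/\mu$. Each set $A_\mu=\{z:L(z,\mu)\ge\sigma_+\}$ is weakly compact.

Given $\mu_1,\dots,\mu_m$, the maximizers associated with their convex hull lie in a ball of $L^2$. The minimax theorem \cite{Sion}, applied on the product of this ball and this hull, shows that $A_{\mu_1}\cap\dots\cap A_{\mu_m}\ne\emptyset$. By compactness, some $z$ belongs to every $A_\mu$. Replace $\mu$ by $t\mu$ in the second expression for $L$. The limit $t\to0$ gives $c(z)\cdot n\ge\sigma_+$. The limit $t\to\infty$ shows that the last integral is nonnegative for every $\mu$, which is \eqref{HJ}.
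\end{proof}

\section{Strict convexity}\label{s:strict}

A calibration is \emph{adapted to $n$} if its flux lies in $\partial\sigma(n)$. By Proposition \ref{prop:dual}, every point of $\partial\sigma(n)$ is the flux of such a calibration.

\begin{prop}[All leaves are calibrated]\label{prop:calibrated}
A calibration adapted to $n$ calibrates every $u\in\M(n)$.
\end{prop}

\begin{proof}
Take $\varphi\in C_c^\infty(B_1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_{1-\delta}$. By \eqref{perarea} and Lemma \ref{lem:defect} $(iii)$,
\[
D_u(B_{(1-\delta)R})\le E(u;B_R)-\langle\dv F_u,\varphi(\cdot/R)\rangle\le(C\delta+o(1))R^{N-1}.
\]
Hence
\begin{equation}\label{zerodensity}
D_u(B_R)=o(R^{N-1}).
\end{equation}
The measure $D_u$ is periodic under $\Gamma=\Gamma(n)$. If $n$ is rational, \eqref{zerodensity} forces $D_u=0$.

Assume now that $n$ is not rational, so that $\{k\cdot n:k\in\Z^N\}$ is dense in $\R$. Set
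\[
u^-=\sup\{u(\cdot+k):\ k\cdot n<0\}.
\]
By \eqref{birkhoff} and (E3), $u(\cdot+k)\to u^-$ locally uniformly and in $H^1_{loc}$ as $k\cdot n\uparrow0$. It follows that $D_{u(\cdot+k)}\to D_{u^-}$ as distributions.

We first show that $D_{u^-}=0$. Otherwise there are $R_0,\gamma,\delta>0$ such that $D_u(B_{R_0}(k))\ge\gamma$ whenever $-\delta<k\cdot n<0$. Fix $k_0\in\Z^N$ with $0<k_0\cdot n<\delta$. Any lattice point within $\sqrt N$ of $n^\perp$ can be moved into $\{-\delta<x\cdot n<0\}$ by adding a bounded multiple of $k_0$. So $B_R$ contains at least $cR^{N-1}$ such points $k$, which contradicts \eqref{zerodensity}.

To pass from $u^-$ to $u$, set $g=u-u^-$ and $G=F_u-F_{u^-}$. If $k\cdot n<k'\cdot n$, then $u(\cdot+k)\le u^-(\cdot+k')$. Hence, for each $x$, the intervals $(u^-(x+k),u(x+k))$, $k\in\Z^N/\Gamma$, are disjoint. Therefore
\begin{equation}\label{finitevolume}
\int_{\R^N/\Gamma}(g+|G|)\le1+\|z\|_{L^1}<\infty .
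\end{equation}
Let $d$ be the rank of $\Gamma$, and $\Pi$ the orthogonal projection onto $\Gamma^\perp$. With $\chi(t)=\min(1,(1-t)_+)$, set
\[
\zeta(x)=\chi(|\Pi x|-R)\,\chi(|x-\Pi x|-T),\qquad A=\{0<\zeta<1\}.
\]
The gradient term of $e$ is convex and $W$ is Lipschitz in $u$. Thus
\[
e(u-\zeta g)\le(1-\zeta)e(u)+\zeta e(u^-)+Cg\,(1+|\nabla u|+|\nabla u^-|)\,\mathbf 1_A .
\]
We compare the minimizer $u$ with $u-\zeta g$, and use (E1) and (E2) on unit cubes. This gives
\[
\int\zeta\,(e(u)-e(u^-))\le C\int_{A'}g,
\]
where $A'$ is the $\sqrt N$-neighborhood of $A$. Since $D_{u^-}=0$, we obtain for large $T$
\[
\langle D_u,\zeta\rangle=\int\zeta\,(e(u)-e(u^-))+\int\nabla\zeta\cdot G\le C\int_{A'}(g+|G|)\le CT^d\,\tau(R)+CT^{d-1}.
\]
Here $\tau(R)$ is the part of the integral \eqref{finitevolume} over $\{|\Pi x|\ge R-\sqrt N\}$, and it tends to $0$ as $R\to\infty$. If $D_u\ne0$, periodicity gives $\langle D_u,\zeta\rangle\ge cT^d$ for all large $R$ and $T$, with a fixed $c>0$. Letting $T\to\infty$ and then $R\to\infty$, we reach a contradiction.
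\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strict}]
Let $n=p/|p|$ and $n'=q/|q|$ be distinct, and suppose that $\sigma(p+q)=\sigma(p)+\sigma(q)$. A point of $\K$ maximizing $c\cdot(p+q)$ then lies in $\partial\sigma(n)\cap\partial\sigma(n')$. A calibration with this flux calibrates any $u\in\M(n)$ and any $u'\in\M(n')$. By Lemma \ref{lem:defect} $(ii)$, these two functions are ordered. But $(u-u')(t(n-n'))\to\pm1$ as $t\to\pm\infty$, a contradiction. Thus no point of $\K$ has two distinct outer unit normals. For a compact convex set, this means that the interior is nonempty and the boundary is $C^1$.
\end{proof}

\section{The faces of the Wulff shape}\label{s:faces}

We fix $n$ and write $\Gamma=\Gamma(n)$. By Proposition \ref{prop:calibrated} and Lemma \ref{lem:defect} $(ii)$, distinct leaves are strictly ordered. We label them by their value at the origin:
\[
\M(n)=\{u_t:\ t\in I\},\qquad u_t(0)=t .
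\]
The set $I$ is closed in $(0,1)$. For each $x$, the map $t\mapsto u_t(x)$ is increasing, and it is bi-Lipschitz by (E2). Its range is closed in $(0,1)$ and accumulates at $0$ and $1$.

It follows that the open set $\mathcal O=(\R^N\times(0,1))\setminus\La(n)$ is the disjoint union of the \emph{gaps}
\[
\{(x,s):\ u_\alpha(x)<s<u_\beta(x)\},\qquad(\alpha,\beta)\text{ a component of }(0,1)\setminus I .
\]
The group $\Z^N$ permutes the gaps. The stabilizer of each gap is $\Gamma$, since a leaf cannot have a period $k$ with $k\cdot n\ne0$.

\subsection{Control of the faces from above}

\begin{prop}[Upper bound]\label{prop:upper}
If $c,c'\in\partial\sigma(n)$, then $c-c'\in\mathrm{span}\,\Gamma$. If $n$ is foliated, then $c=c'$.
\end{prop}

\begin{proof}
Let $z,z'$ be calibrations with fluxes $c,c'$, and let $y$ be a Borel representative of $z-z'$. Both fields calibrate every leaf. By Lemma \ref{lem:defect} $(i)$, for every $t\in I$,
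\[
\int\beta_\ep(s-u_t(x))\,|y(x,s)|^2\,ds\longrightarrow0\quad\text{in }L^1_{loc}(dx).
\]
For almost every $x$, almost every $s$ is a Lebesgue point of $|y(x,\cdot)|^2$. Since $t\mapsto u_t(x)$ is bi-Lipschitz, the integral above tends to $|y(x,u_t(x))|^2$ for almost every $(x,t)\in\R^N\times I$. By Fatou's lemma this limit vanishes almost everywhere. Using the Lipschitz property again, we conclude that $y=0$ almost everywhere on $\La(n)$. This proves the second assertion.

For the first, choose one gap $\{u_{\alpha_i}<s<u_{\beta_i}\}$ in each orbit of $\Z^N$, and set
\[
Y_i(x)=\int_{u_{\alpha_i}(x)}^{u_{\beta_i}(x)}y(x,s)\,ds .
\]
Then $\sum_i\|Y_i\|_{L^1(\R^N/\Gamma)}\le\|y\|_{L^1}$ and $c-c'=\sum_i\int_{\R^N/\Gamma}Y_i$. Moreover $\dv Y_i=0$, because both $z$ and $z'$ calibrate the two leaves that bound the gap.

Let $\xi\perp\Gamma$, let $\Pi$ be the projection onto $\Gamma^\perp$, and let $\chi\in C_c^\infty(\Gamma^\perp)$ equal $1$ near $0$. The function $(\xi\cdot x)\chi(\Pi x/R)$ is a test function on $\R^N/\Gamma$. Its gradient is bounded independently of $R$ and tends pointwise to $\xi$. By dominated convergence, $\xi\cdot\int_{\R^N/\Gamma}Y_i=0$. Hence $\xi\cdot(c-c')=0$.
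\end{proof}

\subsection{Control of the faces from below}

We now lower the potential slightly along a closed curve inside a gap. This does not change $\sigma(n)$. On the other hand, tilted interfaces have to cross the curve, and they save energy at each crossing.

\begin{prop}[Lower bound]\label{prop:lower}
If $n$ has gaps and $k\in\Gamma$ is a primitive vector, then $\partial\sigma(n)$ contains a nontrivial segment parallel to $k$.
\end{prop}

\begin{proof}
Fix a gap and set $b=\frac12(u_\alpha+u_\beta)$. The curve $\{(tk,b(tk)):t\in\R\}$ lies in $\mathcal O$ and is compact modulo $\Z^N$. Choose $\psi\in C_c^\infty(\mathcal O/\Z^N)$, nonnegative and equal to $1$ near this curve. For small $\ep>0$, the potential $\tilde W=W-\ep\psi$ satisfies Assumption \ref{hyp:medium}. Let $\tilde\sigma$ be its surface tension. Clearly $\tilde\sigma\le\sigma$.

By Lemma \ref{lem:persist}, we may fix $\ep$ so small that the leaves of $\tilde W$ in the direction $n$ avoid the support of $\psi$. Such a leaf is flat and has the same energy for both potentials. Hence \eqref{perarea} gives
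\begin{equation}\label{same}
\tilde\sigma(n)=\sigma(n).
\end{equation}

Let $\nu\in\Sph$ satisfy $k\cdot\nu\ne0$, and let $v\in\M(\nu)$ be a leaf of $W$. For each $j\in\Z^N$, the function $t\mapsto v(j+tk)-b(tk)$ changes sign. So the line $j+\R k$ contains a point $x_j$ at which the graph of $v$ meets an integer translate of the curve. By Proposition \ref{prop:exist}, the numbers $x_j\cdot\nu$ are bounded.

By (E1), there is a radius $r_0>0$, independent of $\nu$ and $v$, such that $\psi(x,v(x))=1$ on $B_{r_0}(x_j)$. We take $r_0$ so small that balls centered on distinct lines are disjoint. The lines meet $\nu^\perp$ in a lattice of covolume $1/|k\cdot\nu|$. Therefore
\[
\liminf_{R\to\infty}\frac1{\omega R^{N-1}}\int_{B_R}\psi(x,v(x))\,dx\ge|B_{r_0}|\,|k\cdot\nu| .
\]
Apply \eqref{perarea} to $v$, as a leaf for $W$ and as a flat function for $\tilde W$. With $\kappa=\ep|B_{r_0}|$, we find
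\[
\sigma(p)\ge\tilde\sigma(p)+\kappa\,|k\cdot p|\qquad\text{for all }p\in\R^N .
\]
If $c\in\partial\tilde\sigma(n)$, this inequality shows that $c\pm\kappa k\in\K$. By \eqref{same}, and since $k\cdot n=0$, both points lie in $\partial\sigma(n)$.
\end{proof}

The group $\Gamma$ is generated by primitive vectors. Theorem \ref{th:faces} thus follows from Propositions \ref{prop:upper} and \ref{prop:lower}.

\section{Pinning and invasion}\label{s:dynamics}

Assumption \ref{hyp:wells} holds in this section. It implies that $W(x,u)\ge\kappa_0u^2(1-u)^2$ for some $\kappa_0>0$.

\subsection{Standing fronts in directions with gaps}

We balance the bias by an opposite force supported in the gaps. The leaves of the new balanced problem never meet this force, so they solve the biased equation.

\begin{prop}[Gaps pin the fronts]\label{prop:pin}
If $n$ has gaps and $\|h\|$ is small enough, then $(P^h)$ has a standing front in the direction $n$.
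\end{prop}

\begin{proof}
The open set $\mathcal O$ meets every fiber $\{x\}\times(0,1)$. A partition of unity on $\T^N$ thus provides $\psi\in C_c^\infty(\mathcal O/\Z^N)$ with $\int_0^1\psi(x,s)\,ds=1$ for all $x$. Set
\[
H(x)=\int_0^1h(x,s)\,ds,\qquad W^h(x,u)=W(x,u)-\int_0^u\big(h(x,s)-H(x)\psi(x,s)\big)\,ds .
\]
The last integrand vanishes at $s=0$ and $s=1$, has zero mean on $(0,1)$, and is $C\|h\|$-Lipschitz. Hence $|W^h-W|\le C\|h\|u^2(1-u)^2$, and $W^h$ satisfies Assumption \ref{hyp:medium} when $\|h\|$ is small.

Let $U$ be a leaf of $W^h$ in the direction $n$. By Lemma \ref{lem:persist}, $\psi(x,U(x))\equiv0$ if $\|h\|$ is small enough. The Euler--Lagrange equation then reads $\dv(a\nabla U)=W_u(x,U)-h(x,U)$. The limits of $U$ are given by Proposition \ref{prop:exist}.
\end{proof}

\subsection{A Liouville property in foliated directions}

We use the sliding method \cite{BN}. When $n$ is not rational, we do not know that $t\mapsto u_t$ is continuous in $L^\infty(\R^N)$. For this reason we slide twice.

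\begin{prop}[Liouville property]\label{prop:liouville}
Let $n$ be foliated and let $h$ be a positive bias. If a steady state $U$ of $(P^h)$ satisfies $U\ge1-\rho$ in a half-space $\{x\cdot n\ge\ell\}$, then $U\equiv1$.
\end{prop}

\begin{proof}
We begin with two facts about a steady state $u$ of $(P^0)$ and a steady state $V$ of $(P^h)$. Set $\Sigma(u,V)=\{u>\rho\}\cap\{V<1-\rho\}$. The first fact is
\begin{equation}\label{tails}
u\le V\text{ on }\Sigma(u,V)\quad\Longrightarrow\quad u\le V\text{ on }\R^N .
\end{equation}
Indeed, let $w=(u-V)_+$. Where $w>0$, the values $u$ and $V$ lie both in $[0,\rho]$ or both in $[1-\rho,1]$. There, $W_u(x,u)-W_u(x,V)\ge\rho w$. We test the equation for $u-V$ with $we^{-\delta|x|}$ and use $h\ge0$:
\[
\int\big(\Lambda^{-1}|\nabla w|^2+\rho w^2\big)e^{-\delta|x|}\le\Lambda\delta\int w|\nabla w|\,e^{-\delta|x|}.
\]
For small $\delta$ this forces $w=0$.

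The second fact is
\begin{equation}\label{separate}
u\in\M(n)\text{ and }u\le V\quad\Longrightarrow\quad\inf_{\mathcal S}(V-u)>0\text{ for every slab }\mathcal S .
\end{equation}
If not, integer translates of $u$ and $V$, by vectors $k_j$ with $k_j\cdot n$ bounded, converge to a leaf $u_\infty$ and a steady state $V_\infty\ge u_\infty$ which touch at some point. Since $h\ge0$, (E2) gives $V_\infty=u_\infty$. Then $h(x,u_\infty)=0$ almost everywhere, which contradicts the positivity of $h$.

For each $t\in(0,1)$, the set $\Sigma(u_t,U)$ lies in a slab. It increases with $t$ and is empty for small $t$. By \eqref{tails}, $t^*=\sup\{t:u_t\le U\}$ is positive. If $t^*=1$, then $U(0)=1$ and $U\equiv1$ by (E2). Suppose that $t^*<1$.

Let $t_j\downarrow t^*$. By \eqref{tails}, there are points $x_j$ in a fixed slab with $u_{t_j}(x_j)>U(x_j)$. Choose $k_j\in\Z^N$ with $x_j-k_j\in Q$. Along a subsequence,
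\[
x_j-k_j\to\bar x,\qquad U(\cdot+k_j)\to V,\qquad u_{t^*}(\cdot+k_j)\to u_\alpha,\qquad u_{t_j}(\cdot+k_j)\to u_\beta,
\]
with $0<\alpha\le\beta<1$. We have $u_\alpha\le V$ and $u_\beta(\bar x)\ge V(\bar x)$. By \eqref{separate}, the inequality $u_\beta\le V$ is false. Note also that $V\ge1-\rho$ in a half-space $\{x\cdot n\ge\ell'\}$.

If $k\cdot n>0$, then $u_{t^*}(k)>t^*$, so that $u_{t_j}\le u_{t^*}(\cdot+k)$ for large $j$. In the limit, $u_\beta\le u_\alpha(\cdot+k)$. As in \eqref{finitevolume}, it follows that $u_\beta-u_\alpha$ is integrable on $\R^N/\Gamma(n)$. By (E1), it tends to $0$ at infinity in this quotient. Consequently $t\mapsto u_t$ is continuous from $[\alpha,\beta]$ into $L^\infty(\R^N)$.

Let $\gamma$ be the largest $t\in[\alpha,\beta]$ with $u_t\le V$. Then $\gamma<\beta$. By \eqref{separate} and the continuity just proved, $u_t\le V$ on $\Sigma(u_\beta,V)$ for $t$ slightly larger than $\gamma$. By \eqref{tails}, $u_t\le V$ everywhere. This contradicts the choice of $\gamma$.
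\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{th:pinning}]
Proposition \ref{prop:pin} shows that $(i)$ implies $(ii)$. The choice $h=\delta u(1-u)$ shows that $(ii)$ implies $(iii)$. Proposition \ref{prop:liouville} shows that $(iii)$ implies $(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:alternative}]
$(i)$ Suppose that some direction $n$ has gaps. By Lemma \ref{lem:persist}, so do the nearby rational directions orthogonal to $\Gamma(n)$, and Theorem \ref{th:faces} provides a facet. Hence, if there is no facet, every direction is foliated. The convex function $\sigma$ is then differentiable away from $0$, and so it is $C^1$ there.

Let $h$ be a positive bias. Let $v_R$, with $0\le v_R\le1$, minimize
\[
\int_{B_R}\Big(e(v)+\int_{v(x)}^1h(x,s)\,ds\Big)dx
\]
over $H^1_0(B_R)$. It solves the stationary equation in $B_R$ and is continuous up to the boundary. The strong maximum principle gives $\sup v_R<1$. Extended by $0$, the function $v_R$ is a subsolution of $(P^h)$. The solution starting from it therefore increases to a steady state $U_R\ge v_R$. We show that $U_R\equiv1$ for some $R$.

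The integrand above is nonnegative and the minimum is at most $CR^{N-1}$. So there are $k_R\in\Z^N$ such that the ball of center $k_R$ and radius $R^{1/(2N)}$ lies in $B_R$ and contributes $o(1)$ to the integral. By interior estimates and the positivity of $h$, we get $v_R(\cdot+k_R)\to1$ locally uniformly.

Suppose that $U_R\not\equiv1$ for all $R$. By \eqref{tails} with $u\equiv1$, the set $\{U_R<1-\rho\}$ is nonempty. The largest ball of center $k_R$ contained in $\{U_R\ge1-\rho\}$ thus has a boundary point $x_R$ with $U_R(x_R)=1-\rho$. Its radius tends to infinity. Translate $x_R$ into $Q$ by an integer vector and pass to the limit along a subsequence. We obtain a steady state which is at least $1-\rho$ in a half-space and takes the value $1-\rho$. Every direction is foliated, so this contradicts Proposition \ref{prop:liouville}.

$(ii)$ The normal $n$ to a facet has gaps. For small $\|h\|$, Proposition \ref{prop:pin} gives a standing front $U$ in this direction. Any compactly supported datum with $\sup u_0<1$ lies below some integer translate $U(\cdot+k)$. By comparison, $u(t,\cdot)\le U(\cdot+k)<1$ for all $t$.

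$(iii)$ By compactness of the sphere, there are finitely many facet normals $n_i$ and $c>0$ such that $\min_ix\cdot n_i\le-c|x|$ for all $x$. For small $\|h\|$, there is a standing front $U_i$ in each direction $n_i$. As in $(ii)$, we have $u(t,x)\le\min_iU_i(x+k_i)$ for suitable $k_i\in\Z^N$. The right side tends to $0$ as $|x|\to\infty$.
\end{proof}

\section{Generic media}\label{s:generic}

Following an idea of Ma\~n\'e \cite{Man}, we use the generic differentiability of $\sigma(n)$ with respect to the weight. In a foliated direction this gives one identity between the leaves. We then choose a weight of limited regularity, so that the equation produces infinitely many more.

\begin{proof}[Proof of Theorem \ref{th:generic}]
Fix a rational $n$ and write $\Gamma=\Gamma(n)$. By Theorem \ref{th:faces}, there is a facet with normal $n$ exactly when $n$ has gaps. By Lemma \ref{lem:persist}, this condition is open in the uniform topology. It is thus enough to prove density for $1\le r<\infty$. The cases $r=0$ and $r=\infty$ follow by mollification, and the last assertion follows from Baire's theorem.

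By \eqref{cell}, the map $\theta\mapsto\sigma_\theta(n)$ is concave and nonnegative on the open convex set $\{\theta\in C^r(\T^N):\theta>0\}$. It is therefore continuous. By Mazur's theorem \cite{Phe}, it is G\^ateaux differentiable on a residual set. The weights which belong to $C^{r,1/2}(B)$ for no ball $B$ also form a residual set, since each set $\{\|\theta\|_{C^{r,1/2}(B)}\le m\}$ is closed and has empty interior. Take $\theta$ in both residual sets. We assume that $n$ is foliated and derive a contradiction.

Write $q(s)=s(1-s)$. For a leaf $u$ and $j\ge2$, set
\[
P_j^u(x)=\sum_{k\in\Z^N/\Gamma}q(u(x+k))^j,\qquad
A_j^u(x)=\sum_{k\in\Z^N/\Gamma}(q^j)''(u(x+k))\,|\nabla u(x+k)|^2 .
\]
We first check convergence. The equation is $\Delta u=2\theta\,q(u)q'(u)$, which we may read as a linear equation for $u$ or for $1-u$. Schauder estimates and (E2) then give
\[
\|q(u)\|_{C^{r+1,1/2}(B_1(y))}^2+\|\nabla u\|^2_{C^{r,1/2}(B_1(y))}\le Cq(u(y))^2\le C\int_{B_1(y)}q(u)^2 .
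\]
By (E4), $u$ has finite energy on $\R^N/\Gamma$. So the series $P^u_j$ converges in $C^{r+1,1/2}$, and $A_j^u$ converges in $C^{r,1/2}$. Since $(q')^2=1-4q$, termwise differentiation yields
\begin{equation}\label{recursion}
\Delta P_j^u=A_j^u+2j\,\theta\,(P^u_j-4P^u_{j+1}).
\end{equation}

Let $|\Gamma|$ be the covolume of $\Gamma$ in $n^\perp$. By \eqref{perarea}, for every leaf $u$ and every small $\phi\in C^r(\T^N)$,
\[
\sigma_{\theta+\phi}(n)\le\sigma_\theta(n)+\frac1{|\Gamma|}\int_Q\phi\,P_2^u .
\]
By G\^ateaux differentiability, $P_2^u$ does not depend on the leaf $u$.

Let $u,v$ be two leaves, and suppose that $P_j^u=P_j^v$. Then \eqref{recursion} gives
\[
8j\,\theta\,(P^u_{j+1}-P^v_{j+1})=A_j^u-A_j^v .
\]
If $P^u_{j+1}-P^v_{j+1}$ were nonzero at some point, $\theta$ would be of class $C^{r,1/2}$ near that point. This is excluded. By induction, $P_j^u=P_j^v$ for all $j\ge2$. Evaluate at $x=0$, take $j$-th roots and let $j\to\infty$. We obtain
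\[
\max_kq(u(k))=\max_kq(v(k)).
\]
Now choose $u=u_{1/2}$, for which this maximum is $\frac14$. There are uncountably many leaves, so we may choose $v$ which is not an integer translate of $u$. Distinct leaves do not meet, hence $v(k)\ne\frac12$ for every $k$. The maximum for $v$ is therefore less than $\frac14$. This contradiction shows that $n$ has gaps.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABD} G. Alberti, G. Bouchitt\'e and G. Dal Maso, \emph{The calibration method for the Mumford--Shah functional and free-discontinuity problems}, Calc. Var. Partial Differential Equations 16 (2003).

\bibitem{ABC} N. Ansini, A. Braides and V. Chiad\`o Piat, \emph{Gradient theory of phase transitions in composite media}, Proc. Roy. Soc. Edinburgh Sect. A 133 (2003).

\bibitem{AB} F. Auer and V. Bangert, \emph{Differentiability of the stable norm in codimension one}, Amer. J. Math. 128 (2006).

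\bibitem{Ban} V. Bangert, \emph{On minimal laminations of the torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989).

\bibitem{BN} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991).

\bibitem{BF} G. Bouchitt\'e and I. Fragal\`a, \emph{A duality theory for non-convex problems in the calculus of variations}, Arch. Ration. Mech. Anal. 229 (2018).

\bibitem{CL} L. A. Caffarelli and R. de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001).

\bibitem{CGN} A. Chambolle, M. Goldman and M. Novaga, \emph{Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. 24 (2014); arXiv:1205.1289.

\bibitem{CK} A. Chambolle and L. Kreutz, \emph{Crystallinity of the homogenized energy density of periodic lattice systems}, arXiv:2106.08111.

\bibitem{CT} A. Chambolle and G. Thouroude, \emph{Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem}, Netw. Heterog. Media 4 (2009).

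\bibitem{CFLV} R. Choksi, I. Fonseca, J. Lin and R. Venkatraman, \emph{Anisotropic surface tensions for phase transitions in periodic media}, Calc. Var. Partial Differential Equations 61 (2022).

\bibitem{CFHP} R. Cristoferi, I. Fonseca, A. Hagerty and C. Popovici, \emph{A homogenization result in the gradient theory of phase transitions}, Interfaces Free Bound. 21 (2019).

\bibitem{DHZ} W. Ding, F. Hamel and X.-Q. Zhao, \emph{Transition fronts for periodic bistable reaction-diffusion equations}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{DY} N. Dirr and N. K. Yip, \emph{Pinning and de-pinning phenomena in front propagation in heterogeneous media}, Interfaces Free Bound. 8 (2006).

\bibitem{FM} W. M. Feldman and P. S. Morfe, \emph{The occurrence of surface tension gradient discontinuities and zero mobility for Allen--Cahn and curvature flows in periodic media}, arXiv:2108.00558.

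\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Man} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).

\bibitem{Mar} R. Marziani, \emph{$\Gamma$-convergence and stochastic homogenisation of phase-transition functionals}, ESAIM Control Optim. Calc. Var. 29 (2023).

\bibitem{Mas} D. Massart, \emph{On Aubry sets and Mather's action functional}, Israel J. Math. 134 (2003).

\bibitem{Mat} J. N. Mather, \emph{Differentiability of the minimal average action as a function of the rotation number}, Bol. Soc. Brasil. Mat. 21 (1990).

\bibitem{Mor} P. S. Morfe, \emph{A variational principle for pulsating standing waves and an Einstein relation in the sharp interface limit}, arXiv:2003.07298.

\bibitem{Mos} J. Moser, \emph{Minimal solutions of variational problems on a torus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986).

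\bibitem{Phe} R. R. Phelps, \emph{Convex Functions, Monotone Operators and Differentiability}, Lecture Notes in Math. 1364, Springer, 1993.

\bibitem{QW} W.-X. Qin and Y.-N. Wang, \emph{Invariant circles and depinning transition}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{Sen1} W. Senn, \emph{Strikte Konvexit\"at f\"ur Variationsprobleme auf dem $n$-dimensionalen Torus}, Manuscripta Math. 71 (1991).

\bibitem{Sen2} W. Senn, \emph{Differentiability properties of the minimal average action}, Calc. Var. Partial Differential Equations 3 (1995).

\bibitem{Sion} M. Sion, \emph{On general minimax theorems}, Pacific J. Math. 8 (1958).

\bibitem{Val} E. Valdinoci, \emph{Plane-like minimizers in periodic media: jet flows and Ginzburg--Landau-type functionals}, J. Reine Angew. Math. 574 (2004).

\bibitem{Xin} J. X. Xin, \emph{Existence and nonexistence of traveling waves and reaction-diffusion front propagation in periodic media}, J. Statist. Phys. 73 (1993).

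\end{thebibliography}

\end{document}
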